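\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\supp}{\mathrm{supp}\,}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{remark}[theo]{Remark}
\newenvironment{rem}{\begin{remark}\rm}{\end{remark}}
\newenvironment{pf}[1][Proof.]{\noindent{\it #1}}{\hfill$\Box$\vspace{3mm}}

\title{Classification of AF flows and of the dynamics of classical lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

G.A. Elliott \cite{Ell} classified AF algebras by their dimension groups. D. Handelman and W. Rossmann \cite{HR} extended this to the actions of a compact group which are inner on each member of a generating sequence of finite-dimensional subalgebras. We give the corresponding classification for the group $\R$, and we make it explicit for two families of examples from statistical mechanics. We begin with the terminology; see \cite{BR,Sak} for background.

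A {\em flow} $\alpha$ is a strongly continuous one-parameter automorphism group of a unital $C^*$-algebra $A$. Its generator $\delta$ has a domain $\D(\delta)$, which is an inverse-closed Banach *-algebra in the graph norm. The flows generated by $\delta+\ad ih$, with $h=h^*\in A$, are the {\em inner perturbations} of $\alpha$. Two flows are {\em cocycle conjugate}, written $\alpha\simeq\alpha'$, if one is conjugate to an inner perturbation of the other. (This is the usual notion, since a continuous unitary cocycle is cohomologous to a differentiable one.) We call $\alpha$ an {\em AF flow} if $A$ has an increasing sequence of finite-dimensional $\alpha$-invariant $C^*$-subalgebras with dense union.

In his solution of Sakai's core problem, A. Kishimoto \cite{K1} showed that three classes of flows on a UHF algebra are strictly increasing: the inner perturbations of AF flows, the flows whose domain is an AF Banach algebra, and the approximately inner flows. H. Matui and Y. Sato \cite{MS} found flows outside all three. For the smallest class there are necessary conditions \cite{K1,BK}, a local criterion \cite{K3}, results on KMS states \cite{K0}, and a uniqueness theorem for the universal UHF flow \cite{K2}. We know of no earlier complete invariant. The classification theorems of \cite{Sz} and \cite{HM} deal with Rokhlin flows and with flows on the hyperfinite II$_1$ factor, respectively.

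An inner perturbation can move finitely many energy levels at will, so an invariant should record the levels only approximately. In Section 2 we attach to each flow a complete metric monoid $V(\alpha)$, with an action of $\R$ and a distinguished element $[1]$.

\begin{theo}\label{A}
Two AF flows $\alpha$ and $\alpha'$ are cocycle conjugate if and only if there is an isomorphism of $V(\alpha)$ onto $V(\alpha')$ which takes $[1]$ to an element at finite distance from $[1]$.
\end{theo}

The proof is an intertwining argument in the manner of \cite{Ell}. Most of our work goes into computing the invariant.

Let $H$ be a translation-invariant classical interaction of finite range on $\Omega=\{1,\dots,k\}^{\Z^D}$. It generates an AF flow $\alpha^H$ on the UHF algebra $\bigotimes_{\Z^D}M_k$. The difference $H(\sigma)-H(\sigma')$ makes sense when $\sigma$ and $\sigma'$ differ at finitely many sites. We say that $H$ is {\em non-lattice} if these differences generate a dense subgroup of $\R$. We say that $H$ satisfies the {\em Peierls condition at both ends} if there are constant configurations $\sigma^-,\sigma^+$ and $c>0$ such that
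$$
e_-(\sigma):=H(\sigma)-H(\sigma^-)\geq cN,\qquad e_+(\sigma):=H(\sigma^+)-H(\sigma)\geq cN
$$
whenever $\sigma$ differs from $\sigma^-$, respectively $\sigma^+$, at exactly $N<\infty$ sites. The values of $e_\pm$ form an additive semigroup $S_\pm\ni0$, which we call an {\em excitation spectrum}. The {\em Gibbs bundle} of $H$ is the space of pairs $(\beta,\nu)$, where $\beta\in\R$ and $\nu$ is a finite Gibbs measure at inverse temperature $\beta$. An isomorphism of Gibbs bundles is a homeomorphism which preserves $\beta$ and is linear on each cone of measures.

\begin{theo}\label{B}
Let $H$ and $H'$ be translation-invariant classical interactions of finite range, on lattices of any dimensions, with $k$ and $k'$ letters. Suppose that they are non-lattice and satisfy the Peierls condition at both ends. Then $\alpha^H\simeq\alpha^{H'}$ if and only if
\begin{enumerate}
\item $k$ and $k'$ have the same prime divisors;
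\item $S_-=S_-'$ and $S_+=S_+'$;
\item the Gibbs bundles of $H$ and $H'$ are isomorphic.
\end{enumerate}
\end{theo}

Thus, up to an inner perturbation, the dynamics is determined by the algebra, the phase diagram and two sets of real numbers. No restriction is placed on the phase transitions. The pressure and the multiplicities of the excitations do not appear. Any interaction satisfies the Peierls condition after a suitable strong external field is added. The condition does exclude models with several ground states, such as the Ising model in zero field.

The second family consists of quasi-free flows, for which we obtain a theorem of Weyl--von Neumann type. For a bounded self-adjoint operator $h$ on a separable Hilbert space let $\alpha^h$ be the flow $a(\xi)\mapsto a(e^{ith}\xi)$ on the CAR algebra. Let $X(h)$ be the essential spectrum of $|h|$, and let $\Sigma(h)$ be the closed additive semigroup generated by $X(h)$ and $0$.

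\begin{theo}\label{C}
Suppose that $h$ and $h'$ have no absolutely continuous spectrum. Suppose also that each of $X(h)$ and $X(h')$ contains two positive numbers with irrational ratio and does not have $0$ as an isolated point. Then $\alpha^h\simeq\alpha^{h'}$ if and only if $\Sigma(h)=\Sigma(h')$.
\end{theo}

These theorems are proved in Sections 2, 3 and 4. The last two depend on a positivity lemma, which is left to Section 5.

\section{An invariant for AF flows}

Let $\PP$ be the semiring of finite formal sums $P=z^{E_1}+\cdots+z^{E_n}$, with $n\geq 0$ and real $E_1\leq\cdots\leq E_n$. We call the $E_i$ the {\em levels} of $P$ and write
$$
|P|=n,\qquad N_P(t)=\#\{i\,;\,E_i\leq t\},\qquad P[\beta]=\sum_ie^{-\beta E_i}.
$$
These notations extend additively to the ring $\PP-\PP$. Put $d(P,P')=\max_i|E_i-E_i'|$ if $|P|=|P'|$, and $d(P,P')=\infty$ otherwise. Then $d(P,P')\leq a$ if and only if
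\begin{equation}\label{match}
N_P(t+a)\geq N_{P'}(t)\quad\mbox{and}\quad N_{P'}(t+a)\geq N_P(t)\quad\mbox{for all }t.
\end{equation}
We give $\PP^k$ the maximum metric. A matrix over $\PP$ defines a contractive map.

Let $\alpha$ be any flow on $A$, and let $\delta$ act entrywise on rectangular matrices over $\D(\delta)$. For self-adjoint matrices $h,h'$ over $A$ put
$$
\delta_{h',h}(v)=\delta(v)+ih'v-ivh.
$$
Consider the pairs $(p,h)$, where $p\in M_n(\D(\delta))$ is a projection, $h\in M_n(A)$ is self-adjoint, and $\delta_{h,h}(p)=0$. Define
$$
d((p,h),(p',h'))=\inf\{\|\delta_{h',h}(v)\|\,;\ v^*v=p,\ vv^*=p'\}\in[0,\infty],
$$
where $v$ has entries in $\D(\delta)$. This is a pseudo-metric by the Leibniz rule. Let $V(\alpha)$ be the resulting metric space. It is an abelian monoid under direct sum, and $\R$ acts by $z^t(p,h)=(p,h+t)$, so it is a module over $\PP$. We put $[1]=(1,0)$. By an {\em isomorphism} we mean a $\PP$-linear isometric bijection.

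The space $V(\alpha)$ is complete. Indeed, for $v$ as above, $a=-iv^*\delta_{h',h}(v)$ is a self-adjoint element of $pM_n(A)p$ with $\delta_{h',h+a}(v)=0$. Hence a sequence whose successive distances are summable can be represented as $(p,h_n)$ with $(h_n)$ convergent in norm.

Now let $\alpha$ be an AF flow with invariant subalgebras $\C=A_0\subset A_1\subset\cdots$. Write $\alpha_t|A_n=\Ad e^{itH_n}$, with $H_0=0$, and let $k_n$ be the number of simple summands of $A_n$. The element $H_{n+1}-H_n$ lies in $A_{n+1}\cap A_n'$. Its spectra in the summands of this algebra, counted with multiplicity, form a $k_{n+1}\times k_n$ matrix $\chi_n$ over $\PP$ without zero rows or columns. We call $(\chi_n)$ a {\em diagram} of $\alpha$; it is a Bratteli diagram with an energy on each edge. Every such sequence with $k_0=1$ determines an AF flow up to conjugacy, $H_n$ being the diagonal matrix of the energies of paths of length $n$. Telescoping does not change the flow.

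\begin{prop}\label{limit}
For an AF flow, $V(\alpha)$ is the separated completion of the inductive limit of $(\PP^{k_n},\chi_n)$, where the distance of two elements is the limit of their distances in $\PP^{k_n}$.
\end{prop}
\begin{pf}
To a pair $(p,h)$ over $A_n$ assign the spectra of $H_n+h$ on the range of $p$ in the summands of $A_n$. The distance between the unitary orbits of two self-adjoint matrices is the distance $d$ between their spectra, by Weyl's inequality. So $V(\alpha|A_n)=\PP^{k_n}$, and the inclusion of $A_n$ in $A_{n+1}$ induces $\chi_n$.

The union of the $A_n$ is a core for $\delta$, and holomorphic functional calculus is continuous in the graph norm. Given a pair $(p,h)$ over $A$, we can therefore find a projection $p'$ over some $A_n$ which is close to $p$ in the graph norm, and a self-adjoint $h_0$ over $A_n$ which is close to $h$. Then $b=\delta_{h_0,h_0}(p')$ is small, and $(p',h_0+i[b,p'])$ is a pair over $A_n$. The partial isometry $p'(pp'p)^{-1/2}$ shows that it is close to $(p,h)$. Likewise, a partial isometry between two pairs over $A_n$ can be approximated in the graph norm by one over some $A_m$, by taking the polar part of a compressed approximant. So the distance in $V(\alpha)$ is the limit of the distances at the finite stages.
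\end{pf}

The algebraic inductive limit is a dimension module of the kind used in \cite{HR,Tun}. It is the completion which is unchanged by inner perturbations.

\vspace{3mm}
\begin{pf}[Proof of Theorem \ref{A}.]
If $\alpha'$ is generated by $\delta+\ad ib$, then $(p,h)\mapsto(p,h-b\otimes1)$ is an isomorphism of $V(\alpha)$ onto $V(\alpha')$, and it takes $[1]$ to within $\|b\|$ of $[1]$. This gives the necessity.

For the converse we first note the following.

\smallskip
\noindent$(\dagger)$ If two diagrams satisfy $\sum_nd(\chi_n,\chi_n')<\infty$, where $d$ is the maximum over the entries, then their flows are cocycle conjugate.

\smallskip
\noindent Indeed, matching the edges realizes both flows on the same sequence $(A_n)$. Then $H_n'-H_n$ converges in norm to some $b$, and $\delta'=\delta+\ad ib$ on the common core $\bigcup_nA_n$.

Identify $V(\alpha)$ and $V(\alpha')$ by the given isomorphism. Write $V_n=\PP^{k_n}$ and $V_n'=\PP^{k_n'}$. These modules are free, and each family has dense image. After telescoping we can choose inductively matrices $\mu_n:V_n\to V_n'$ and $\nu_n:V_n'\to V_{n+1}$, $n\geq1$, which move the image of each basis vector by less than $2^{-n}$. By Proposition \ref{limit}, placing the target of each new map at a sufficiently late stage ensures that
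$$
d(\nu_n\mu_n,\chi_n)<2^{1-n},\qquad d(\mu_{n+1}\nu_n,\chi_n')<2^{1-n}.
$$
The hypothesis on $[1]$ allows us to arrange in the same way that $d(\mu_1\chi_0,\chi_0')<\infty$. These relations show that $\mu_n$ and $\nu_n$ have no zero rows or columns. Hence $\chi_0,\mu_1,\nu_1,\mu_2,\dots$ is the diagram of an AF flow. Telescoping it in the two possible ways and using $(\dagger)$, we see that this flow is cocycle conjugate to both $\alpha$ and $\alpha'$.
\end{pf}

\section{Classical lattice systems}

In this section $H$ satisfies the hypotheses of Theorem \ref{B}. We will describe an element of $V(\alpha^H)$ by its class in $K_0$, two formal series, and a free energy function.

Let each term of $H$ have diameter at most $r\geq1$ in the maximum norm of $\Z^D$. Put $\Lambda_n=[-rn,rn]^D$ and let $H_n$ be the sum of the terms meeting $\Lambda_n$. We normalize each term to vanish at $\sigma^-$. Write $\sigma\sim_n\eta$ if $\sigma=\eta$ off $\Lambda_n$. Let $\Omega_\pm$ be the countable set of configurations which differ from $\sigma^\pm$ at finitely many sites. A site where $\sigma$ differs from $\sigma^-$ is called a {\em defect}.

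Each $S_\pm$ has finite intersection with every bounded set. Each generates the group $\Gamma$ of all energy differences, since any finite pattern can be placed in $\sigma^\pm$. As $\Gamma$ is dense and finitely generated, $S_\pm$ contains two numbers with irrational ratio. So for each $\epsilon>0$ there is $L(\epsilon)\geq\epsilon$ such that
\begin{equation}\label{dense}
S_\pm\cap(u,u+\epsilon]\neq\emptyset\quad\mbox{for all }u\geq L(\epsilon)-\epsilon.
\end{equation}

For $A_n$, $n\geq1$, we take the full matrix algebra of $\Lambda_n$ tensored with the diagonal algebra of $\Lambda_{n+1}\setminus\Lambda_n$. Its summands are indexed by boundary conditions. A locally constant function $x:\Omega\to\PP$ defines an element of the inductive limit in Proposition \ref{limit}, whose components at a large stage $n$ are
$$
x_n(\eta)=\sum_{\sigma\sim_n\eta}z^{H_n(\sigma)}x(\sigma).
$$
Every element of the inductive limit arises in this way, and $[1]$ is the constant function $1$. We use the same notation for functions with values in $\PP-\PP$. Replacing $H$ by $-H$ and $z$ by $z^{-1}$ interchanges the two ends, so we will usually discuss only the lower one.

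Let $K$ be the space of pairs $(\beta,\nu)$ with $\nu$ a Gibbs probability measure at $\beta$. Its projection to $\R$ is proper and surjective.

\begin{lem}\label{gibbs}
(1) If $\sigma\notin\Omega_-$, then its energy can be lowered by an arbitrarily large amount by changing finitely many letters.

(2) For a non-empty clopen set $C$ let $e(C)$ be the minimum of $e_-$ on $C\cap\Omega_-$. Then $\nu(C)e^{\beta e(C)}$ is bounded above and away from zero for $(\beta,\nu)\in K$ with $\beta$ large.

(3) The Gibbs probability measure is unique for small $|\beta|$ and for large $|\beta|$.
\end{lem}
\begin{pf}
(1) Let $N_n$ be the number of defects in $\Lambda_n$. Removing them lowers the energy by at least $cN_n-c_1(N_{n+1}-N_n)$, for a constant $c_1$. Since $N_n$ tends to infinity at most polynomially, this is at least $cN_n/2$ for infinitely many $n$.

(2) The energy of every $\sigma\in C$ can be lowered by at least $e(C)$, and the same change works on a cylinder containing $\sigma$. This cylinder has measure at most $e^{-\beta e(C)}$. Finitely many such cylinders cover $C$, which gives the upper bound. In particular the probability of a defect at a given site is $O(e^{-\beta c})$. Thus a fixed cylinder about $\sigma^-$ has measure tending to $1$, and inserting a minimizing pattern gives the lower bound.

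(3) For small $|\beta|$ this is Dobrushin's theorem \cite{Geo}. For large $\beta$ we use disagreement percolation \cite{vdB}. The bound $O(e^{-\beta c})$ holds, by the same proof, conditionally on the configuration outside a fixed box around the site. Let $\sigma,\tau$ be independent samples of Gibbs measures $\nu,\nu'$. A self-avoiding path with steps of length at most $r$ has a fixed proportion of sites whose boxes are disjoint. Counting paths shows that, for large $\beta$, almost surely no infinite such path consists of defects of $\sigma$ or $\tau$.

Fix a box $\Lambda$. Let $\Delta$ consist of $\Lambda$ and all defects of $\sigma$ or $\tau$ which are joined to $\Lambda$ by such a path of defects. Exchanging $\sigma$ and $\tau$ on $\Delta$ is an involution. It preserves the sum of the energies, because $\sigma$ and $\tau$ agree at the sites outside $\Delta$ within distance $r$ of it. Hence it preserves $\nu\times\nu'$, and $\nu=\nu'$ on $\Lambda$.
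\end{pf}

By a {\em series} we mean a formal sum $Q=\sum_uQ(u)z^u$ with integer coefficients whose support has finite intersection with each half-line $(-\infty,E]$. We write $o(Q)$ for its least level and $N_Q(t)=\sum_{u\leq t}Q(u)$. The series with constant term $1$ and support in $S_\pm$ form a multiplicative group $U_\pm$.

\begin{lem}\label{series}
For each locally constant $y:\Omega\to\PP-\PP$ there is a series $Q_y^-$ with the following property. Given $E$, for all large $n$ and all $\eta\in\Omega_-$,
\begin{equation}\label{factor}
\sum_{\sigma\sim_n\eta}z^{e_-(\sigma)}y(\sigma)\equiv Q_y^-\sum_{\sigma\sim_n\eta}z^{e_-(\sigma)},
\end{equation}
where $\equiv$ means equality of the coefficients at all levels up to $E$.
\end{lem}
\begin{pf}
Call the two sums $T_n(\eta)$ and $B_n(\eta)$. We claim that
$$
T_n(\eta)B_m(\sigma^-)\equiv B_n(\eta)T_m(\sigma^-)
$$
for large $n,m$ and all $\eta$. Both sides are sums over pairs $(\sigma,\tau)$, and only pairs with $e_-(\sigma)+e_-(\tau)$ below a fixed bound matter. Such pairs have boundedly many defects. Form the set $\Delta$ of the preceding proof, starting from a box on which $y$ depends. It lies in $\Lambda_n\cap\Lambda_m$ when $n,m$ are large, and exchanging $\sigma$ and $\tau$ on $\Delta$ proves the claim.

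Now $B_m(\sigma^-)\in U_-$. The case $\eta=\sigma^-$ shows that the coefficients of $T_m(\sigma^-)/B_m(\sigma^-)$ up to any given level become independent of $m$. Let $Q_y^-$ be the limit. The claim then gives (\ref{factor}).
\end{pf}

Let $Q_y^+$ be the corresponding series after $H$ and $z$ are replaced by $-H$ and $z^{-1}$. Both series depend only on the $y_n$ for large $n$. They may have negative coefficients even when $y$ takes values in $\PP$, so we need a weaker notion of positivity.

Let $S=S_\pm$, and let $\phi:\R\to\Z$ vanish on a half-line $(-\infty,t_0)$. Write $\supp\phi=\{t\,;\,\phi(t)\neq0\}$. A point $t\in\supp\phi$ is {\em minimal} if $\phi(t-s)=0$ for all non-zero $s\in S$. Every point of $\supp\phi$ is the sum of a minimal point and an element of $S$. We call $\phi$ {\em $S$-positive} if it is positive at all its minimal points. This applies in particular to the coefficients of a series.

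\begin{lem}\label{spos}
(1) Let $\phi=\sum_i\phi_i$ be a pointwise finite sum of $S$-positive functions vanishing on a common half-line. Then $\phi$ is $S$-positive, and $\supp\phi_i\subset\supp\phi+S$.

(2) Let $Q\neq0$ be an $S$-positive series and $\epsilon>0$. If a series $Q'$ agrees with $Q$ up to level $o(Q)+L(\epsilon)$, then $t\mapsto N_Q(t+\epsilon)-N_{Q'}(t)$ is non-zero and $S$-positive.
\end{lem}
\begin{pf}
(1) If some $\phi_i(t)\neq0$, take the largest $s\in S$ for which some $\phi_j(t-s)\neq0$. All the non-zero values $\phi_j(t-s)$ are then positive, so $\phi(t-s)>0$. Both assertions follow.

(2) The function $\psi(t)=\sum_{0<u\leq\epsilon}Q(t+u)$ is $S$-positive by (1), and $\supp\psi+S$ contains $[o(Q)-\epsilon,o(Q))$. The given function equals $\psi$ for $t\leq o(Q)+L(\epsilon)-\epsilon$. By (\ref{dense}) it has no minimal point beyond this range.
\end{pf}

Let $W$ consist of $0$ and all quadruples $w=(m,Q^-,Q^+,F)$ such that:
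\begin{itemize}
\item $m$ is a positive element of $\Z[1/k]$;
\item $Q^\pm$ is a non-zero $S_\pm$-positive series;
\item $F:K\to\R$ is continuous, and $Z=me^{-\beta F}$ is affine in $\nu$;
\item $F\to o(Q^-)$ as $\beta\to\infty$, and $F\to-o(Q^+)$ as $\beta\to-\infty$.
\end{itemize}
We add quadruples by adding $m$, $Q^\pm$ and $Z$, and we put $z^tw=(m,z^tQ^-,z^{-t}Q^+,F+t)$. Write $w_1\preceq w_2$ if $m_1=m_2$, $F_1\leq F_2$, and
$$
N_{Q_1^-}-N_{Q_2^-}\mbox{ is $S_-$-positive},\qquad N_{Q_2^+}-N_{Q_1^+}\mbox{ is $S_+$-positive}.
$$
By Lemma \ref{spos} this relation is transitive and compatible with sums, and $w\preceq z^aw$ for $a\geq0$. Hence
$$
\rho(w_1,w_2)=\inf\{a\geq0\,;\ w_1\preceq z^aw_2,\ w_2\preceq z^aw_1\}
$$
is a pseudo-metric, if we place $0$ at infinite distance from the other elements.

We say that $w_1$ is an {\em $(L,\epsilon)$-approximation} of $w$ if $m_1=m$, $|F_1-F|\leq\epsilon$, and $Q_1^\pm$ agrees with $Q^\pm$ up to level $o(Q^\pm)+L$. If $L\geq L(\epsilon)$, this implies $\rho(w_1,w)\leq\epsilon$ by Lemma \ref{spos}.

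For a non-zero locally constant $x:\Omega\to\PP$ let $m_x$ be the mean of $|x(\sigma)|$ under the uniform measure. Define
$$
Z_x(\beta,\nu)=\int x(\sigma)[\beta]\,d\nu(\sigma)=m_xe^{-\beta F_x(\beta,\nu)},\qquad w(x)=(m_x,Q_x^-,Q_x^+,F_x).
$$

\begin{prop}\label{isometry}
The map $x\mapsto w(x)$, with $w(0)=0$, is a $\PP$-linear map into $W$, and $\rho(w(x),w(x'))=d(x,x')$.
\end{prop}
\begin{pf}
By (\ref{factor}) with $\eta=\sigma^-$, the coefficient of $Q_x^-$ at a minimal point is a coefficient of $x_n(\sigma^-)$. So $Q_x^-$ is $S_-$-positive. Its least level is the least level of any $z^{e_-(\sigma)}x(\sigma)$, $\sigma\in\Omega_-$. By Lemma \ref{gibbs}(2) this is the limit of $F_x$ at $+\infty$. For large $n$ the Gibbs property gives
\begin{equation}\label{dlr}
Z_x(\beta,\nu)=\int\frac{x_n(\eta)[\beta]}{1_n(\eta)[\beta]}\,d\nu(\eta).
\end{equation}
The integrand is $m_x+\beta g(\eta)+O(\beta^2)$ with $g$ locally constant. So $F_x$ extends continuously to $\beta=0$, and $w(x)\in W$. Linearity is clear.

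Suppose that $d(x,x')<a$ and put $y=x-z^ax'$. For large $n$ and all $\eta$ we have $|y_n(\eta)|=0$ and $N_{y_n(\eta)}\geq0$. Then $m_x=m_{x'}$. Since
$$
y_n(\eta)[\beta]=\beta\int N_{y_n(\eta)}(t)e^{-\beta t}dt,
$$
(\ref{dlr}) gives $F_x\leq F_{x'}+a$. At a minimal point $t$ of $N_{Q_y^-}$, (\ref{factor}) gives $N_{Q_y^-}(t)=N_{y_n(\sigma^-)}(t)\geq0$ for large $n$. The upper end is symmetric. Thus $w(x)\preceq z^aw(x')$, and we obtain $\rho\leq d$. The opposite inequality follows from (\ref{match}) and Lemma \ref{positive} below.
\end{pf}

\begin{prop}\label{range}
Given $w\in W\setminus\{0\}$ and $L,\epsilon>0$, some $w(x)$ is an $(L,2\epsilon)$-approximation of $w$. Consequently $V(\alpha^H)$ is the separated completion of $(W,\rho)$.
\end{prop}
\begin{pf}
We first realize $m$ and the two truncated series. For $\xi\in\Omega_-$ let $C(\xi,n)$ be the set of configurations which equal $\xi$ on $\Lambda_n$. For large $n$ the lower series of its indicator function lies in $z^{e_-(\xi)}U_-$.

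Start from $x=0$. We correct the coefficients of $Q_x^-$ at the finitely many levels $u\in\supp Q^-+S_-$ with $u\leq o(Q^-)+L$, in increasing order. To raise the coefficient at $u$ by one, add $z^u1_{C(\sigma^-,n)}$. At a minimal point of $Q^-$ the current coefficient is zero, so this is done at least once, and that point becomes a level of $x(\sigma^-)$.

If the coefficient at $u$ has to be lowered, write $u=u_0+e_-(\xi)$ with $u_0$ minimal and $\xi\neq\sigma^-$. Translate $\xi$ so far away that $x=x(\sigma^-)$ on $C(\xi,n)$ for large $n$, and subtract $z^{u_0}1_{C(\xi,n)}$. This keeps the values of $x$ in $\PP$ and does not change $x(\sigma^-)$. Both operations affect $Q_x^-$ only on $u+S_-$.

By taking all the cylinders small we make $m_x<m/3$, and we put $o(Q_x^+)$ beyond $o(Q^+)+L$. Add a function constructed in the same way for the upper end. Finally add an integer multiple of the indicator of a cylinder which prescribes many letters of $\sigma^-$ and many of $\sigma^+$. This makes $m_x=m$ without affecting either truncated series.

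It remains to correct the free energy. We claim that there is a continuous $f:\R\times\Omega\to(0,\infty)$ such that
\begin{equation}\label{patch}
e^{-\epsilon|\beta|}Z\leq\int f(\beta,\sigma)x(\sigma)[\beta]\,d\nu\leq e^{\epsilon|\beta|}Z\quad\mbox{on }K,
\end{equation}
and such that $G=-\beta^{-1}\log f$ extends to a continuous function of compact support. For large $|\beta|$ we take $f=1$, since $F-F_x$ vanishes at infinity. For small $|\beta|$ the Gibbs measure is unique, and we take the scalar $e^{-\beta(F-F_x)}$.

Near any $\beta_0\neq0$ we proceed as follows. Approximate the continuous affine function $Z(\beta_0,\cdot)$ uniformly by $\nu\mapsto\nu(g)$, with $g\in C(\Omega)$. Let $\mathcal{E}_n$ be the Gibbs conditional expectation at $\beta_0$, given the letters off $\Lambda_n$. Then $\mathcal{E}_ng>0$ for large $n$, since otherwise a limit of finite-volume Gibbs measures would satisfy $\nu(g)\leq0$. The function $f=\mathcal{E}_ng/\mathcal{E}_n(x[\beta_0])$ satisfies $\nu(fx[\beta_0])=\nu(g)$. So it satisfies (\ref{patch}) strictly at $\beta_0$, and hence nearby. A partition of unity in $\beta$ proves the claim.

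We would like to shift the levels of $x(\sigma)$ by $G(\beta,\sigma)$. To do so we estimate $\beta$ from $\sigma$. The pressure
$$
p(\beta)=\lim_n|\Lambda_n|^{-1}\log1_n(\eta)[\beta]
$$
exists uniformly in $\eta$ and locally uniformly in $\beta$. It is strictly convex because not all energy differences vanish \cite{GR,Geo}. By the Peierls condition its derivative tends to $0$ at $+\infty$ and to $-\bar e$ at $-\infty$, where $\bar e$ is the energy per site of $\sigma^+$. Hence there is a continuous monotone surjection $b:(0,\bar e)\to\R$ such that $-u$ is a subgradient of $p$ at $b(u)$.

Put $u_n=H_n/|\Lambda_n|$. Since $|\Lambda_n|^{-1}\log\nu(e^{-tH_n})\to p(\beta+t)-p(\beta)$, Chebyshev's inequality shows that $b(u_n)\to\beta$ in $\nu$-probability, uniformly on compact subsets of $K$. Define
$$
h_n(\sigma)=G(b(u_n(\sigma)),\sigma),
$$
with the value zero when $u_n\notin(0,\bar e)$. There is $\theta>0$ such that every $h_n$ vanishes off the clopen set $\{\theta\leq u_n\leq\bar e-\theta\}$. Change $h_n$ on this set by at most $1/n$ to make it locally constant, and put $x^{(n)}=z^{h_n}x$.

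On a compact subset of $K$, the difference between $Z_{x^{(n)}}$ and the integral in (\ref{patch}) is at most a constant times $|\beta|\,\nu(|h_n-G(\beta,\cdot)|)$. This is $|\beta|$ times a quantity tending uniformly to zero. For all $\beta$ above a fixed bound and all large $n$,
$$
\nu(h_n\neq0)\leq k^{|\Lambda_n|}e^{-\beta\theta|\Lambda_n|/2}\leq e^{-\beta\theta|\Lambda_n|/4}.
$$
The $h_n$ are uniformly bounded and $F_x$ is bounded, so $Z_{x^{(n)}}/Z_x\to1$ uniformly in this range. The same holds near $-\infty$. Thus $|F_{x^{(n)}}-F|\leq2\epsilon$ on all of $K$ for large $n$.

Finally $m_{x^{(n)}}=m$. If $\sigma\in\Omega_\pm$ and $h_n(\sigma)\neq0$, then $e_\pm(\sigma)$ is at least a positive constant times $|\Lambda_n|$. So the truncated series are unchanged for large $n$.
\end{pf}

To recover $S_-$ from the invariant we use the following condition on $V(\alpha)$ and a number $s>0$.

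\medskip
\noindent{\it Condition $(s)$.} For each $x\in V(\alpha)$ and $\epsilon>0$ there are $y\in V(\alpha)$ and $P\in\PP$, with all levels of $P$ in $\{0\}\cup[s+1,\infty)$, such that $d(z^sx+y,Px)<\epsilon$.

\begin{lem}\label{recover}
$V(\alpha^H)$ satisfies Condition $(s)$ if and only if $s\in S_-$.
\end{lem}
\begin{pf}
Assume the condition and take $x=[1]$. We may take $y$ in the algebraic inductive limit. At a large stage, with boundary condition $\sigma^-$, the number $s$ is a level of $z^sx+y$, while the levels of $Px$ lie in $S_-\cup[s+1,\infty)$. Letting $\epsilon\to0$ gives $s\in S_-$.

Conversely let $s\in S_-$. It is enough to consider $x=(m,Q^-,Q^+,F)\in W$. Put $P=2+2z^T$ with $T$ large. Let $y$ have first entries $3m$, $(P-z^s)Q^-$ and $(2+2z^{-T})Q^+$, and let its function $Z$ be $(P-z^s)[\beta]$ times that of $x$. The series $(2-z^s)Q^-$ has the same minimal points as $Q^-$, with doubled coefficients there. It follows that $y\in W$. Now $z^sx+y$ and $Px$ differ only in their upper series, and only at levels at least $T-s$ above the least one. So their distance tends to zero as $T\to\infty$.
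\end{pf}

\begin{pf}[Proof of Theorem \ref{B}.]
Suppose that (1), (2) and (3) hold. By Lemma \ref{gibbs}(3), we can multiply the isomorphism of Gibbs bundles by a positive continuous function of $\beta$ so that it preserves total mass for small and for large $|\beta|$. Extend the functions $Z$ homogeneously to the cones and transport them by this isomorphism, keeping $m$ and $Q^\pm$. The function $F$ is unchanged near $0$ and $\pm\infty$. So we obtain a $\PP$-linear bijection of $W$ onto $W'$ which preserves $\preceq$ in both directions.

By Proposition \ref{range} this gives an isomorphism of $V(\alpha^H)$ onto $V(\alpha^{H'})$ which preserves $m$. Two functions with the same $m$ have components of equal sizes at a large stage, so elements with the same $m$ are at finite distance. Theorem \ref{A} now gives $\alpha^H\simeq\alpha^{H'}$.

Conversely suppose that $\alpha^H\simeq\alpha^{H'}$. The UHF algebras are isomorphic, which gives (1). Lemma \ref{recover} and its counterpart at the upper end give (2). For (3), consider the additive maps $\omega:V(\alpha^H)\to[0,\infty)$ such that
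$$
\omega(z^tx)=e^{-\beta t}\omega(x),\qquad\omega(x)\leq e^{|\beta|d(x,y)}\omega(y)\quad\mbox{when }d(x,y)<\infty.
$$
A Gibbs measure $\nu$ defines such a map $x\mapsto Z_x(\beta,\nu)$, by Proposition \ref{isometry}. In the other direction, $C\mapsto\omega(1_C)$ is a measure which determines $\omega$. It is a Gibbs measure, because $1_{C'}=z^a1_C$ in $V(\alpha^H)$ when a local change with energy difference $a$ carries $C$ onto $C'$. Hence the Gibbs bundle is the space of these pairs $(\beta,\omega)$, with the topology of pointwise convergence.
\end{pf}

\begin{rem}
Condition (3) is automatic for chains, which have no phase transitions. For example, take four letters with energies $0,1,\sqrt2,1+\sqrt2$, and add the energy $\sqrt2-1$ for each pair of adjacent sites both carrying the second letter. Then $S_\pm=\N+\N\sqrt2$, where $0\in\N$. So this flow is cocycle conjugate to the product flow without the pair interaction.

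Phase transitions do occur under our hypotheses. On $\Z^2$ take two letters of spin $+$ with energies $0$ and $2a$, and $q$ letters of spin $-$ with energy $a$. Add the energy $J$ for each pair of neighbours with opposite spins, where $a>4J>0$ and $a/J$ is irrational. When $2\cosh\beta a=q$ the spins form an Ising model in zero field, which has several Gibbs measures if $q$ is large and $\beta>0$.
\end{rem}

\begin{rem}
The non-lattice hypothesis cannot be dropped. The product flows with one-site spectra $(1+z)^2$ and $(1+z)(1+z^2)$ satisfy (1), (2) and (3). Multiplication by $1+z^2$ has dense range in the invariant of the second flow. It does not for the first: if $d((1+z^2)P,(1+z)^n)<1/2$, rounding the levels of $P$ to integers would show that $1+z^2$ divides $(1+z)^n$. So for periodic flows the complex zeros of the partition function matter, as in \cite{Han}.
\end{rem}

\section{Quasi-free flows}

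For non-zero $P_i\in\PP$ write $\bigotimes_iP_i$ for the product flow whose $i$-th Hamiltonian has spectrum $P_i$. Its invariant is the completion of the set of fractions $P/(P_1\cdots P_n)$. If each factor is repeated infinitely often, these fractions form a semiring, in which $d(xy,x'y)\leq d(x,x')$. The completion is then a semiring too.

We use the theorem of Carey and Pincus \cite{CP}: a bounded self-adjoint operator without absolutely continuous spectrum is the sum of a diagonal operator and a self-adjoint operator of trace class. A trace class perturbation of $h$ gives an inner perturbation of $\alpha^h$. So, by the Jordan--Wigner isomorphism,
$$
\alpha^h\simeq\bigotimes_n(1+z^{\lambda_n}),
$$
where $(\lambda_n)$ is a bounded non-negative sequence whose set of limit points is $X(h)$. Let $(\lambda_n')$ be the corresponding sequence for $h'$. Under the hypotheses of Theorem \ref{C}, $0\in X(h)$ if and only if $\Sigma(h)=[0,\infty)$.

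\vspace{3mm}
\begin{pf}[Proof of Theorem \ref{C}.]
Choose a dense sequence $(\mu_j)$ in $X(h)\setminus\{0\}$ with $\mu_1/\mu_2$ irrational. Let $\gamma$ be the product flow in which each $1+z^{\mu_j}$ occurs infinitely often. Let $\gamma_j$ be the product of infinitely many copies of $(1+z^{\mu_1})\cdots(1+z^{\mu_j})$. There are contractive semiring homomorphisms $V(\gamma_j)\to V(\gamma)$.

For $j\geq2$ Section 3 applies to $\gamma_j$, with $K=\R$ and
$$
S_\pm=S_j:=\N\mu_1+\cdots+\N\mu_j.
$$
The bound $L(\epsilon)$ for $S_2$ works for all $j$. On fractions the data $m$, $Q^\pm$ and $Z$ are multiplicative. Suppose that $w\in W$ has $m$ a power of $2$, and that each $Q^\pm$ is a monomial $z^t$ times an element of $U_\pm$. Then $(m^{-1},(Q^-)^{-1},(Q^+)^{-1},-F)\in W$. Products of approximants of these two elements, as in Proposition \ref{range}, converge to $1$. So $w$ is invertible in $V(\gamma_j)$.

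We claim that
\begin{equation}\label{absorb}
\gamma\otimes\alpha^{h'}\simeq\gamma\quad\mbox{if }\Sigma(h')\subset\Sigma(h).
\end{equation}
Put $\epsilon_i=2^{-i}$ and $L_i=L(\epsilon_i)$. Group the factors $1+z^{\lambda_n'}$ into consecutive finite blocks $P_0,P_1,\dots$. We can do this so that, for $i\geq1$, the extreme levels of $P_i$ are more than $2L_i+4$ apart, and every level up to $L_i+2$ is within $\epsilon_i$ of $\Sigma(h)$. The latter requirement is empty if $\Sigma(h)=[0,\infty)$. Otherwise $\lambda_n'$ is eventually bounded away from zero. Such a level is then a sum of boundedly many $\lambda_n'$, all close to $X(h')$ if the block starts late enough.

The levels of $P_i$ are symmetric about their midpoint. So for some $j$ we can move them by at most $2\epsilon_i$ to obtain $P_i'$ with the following properties: its extreme levels are simple, and a level within $L_i$ of an extreme one differs from it by an element of $S_j$. Truncating the two series of $P_i'$ gives an invertible element of $V(\gamma_j)$. Its image $w_i\in V(\gamma)$ satisfies $d(P_i,w_i)\leq3\epsilon_i$. Put $w_0=|P_0|$.

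The invariant of $\gamma\otimes\bigotimes_iP_i$ is the completion of the set of fractions $x/(P_0\cdots P_i)$ with $x\in V(\gamma)$. The formula
$$
\frac{x}{P_0\cdots P_i}\longmapsto\lim_{n\to\infty}xP_{i+1}\cdots P_n(w_0\cdots w_n)^{-1}
$$
defines a $\PP$-linear map into $V(\gamma)$, since $\sum\epsilon_i<\infty$. It is isometric, because multiplication by an invertible element is isometric. The image of $xw_0\cdots w_i/(P_0\cdots P_i)$ tends to $x$, so the range is dense. The image of $[1]$ is at finite distance from $[1]$. Theorem \ref{A} gives (\ref{absorb}).

A summable change of a subsequence of $(\lambda_n)$ exhibits $\gamma$ as a tensor factor. Since $\gamma\otimes\gamma\simeq\gamma$, we get $\alpha^h\simeq\alpha^h\otimes\gamma$. Then (\ref{absorb}) with $h'=h$ gives $\alpha^h\simeq\gamma$. If $\Sigma(h)=\Sigma(h')$, it follows that $\alpha^h\simeq\alpha^h\otimes\alpha^{h'}$, and by symmetry $\alpha^h\simeq\alpha^{h'}$.

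Conversely suppose that $\alpha^h\simeq\alpha^{h'}$, and let $s=\mu_j$. By Lemma \ref{recover}, Condition $(s)$ holds for $x=1$ in $V(\gamma_{j+1})$. Multiplying by $x$, we see that it holds throughout $V(\gamma)$, and hence in $V(\alpha^{h'})$. Apply it to the fraction $1/\prod_{n\leq N}(1+z^{\lambda_n'})$. This shows that $s$ is arbitrarily close to finite sums of the $\lambda_n'$ with $n>N$, for every $N$. If $0\notin X(h')$, these sums have boundedly many terms, and so $s\in\Sigma(h')$. If $0\in X(h')$ this is trivial. Thus $\Sigma(h)\subset\Sigma(h')$, and equality follows by symmetry.
\end{pf}

\section{A positivity lemma}

We return to the setting of Section 3 and prove the statement which was used in Proposition \ref{isometry}. Following the practice for dimension groups \cite{GH,Han}, we test positivity on extremal invariant measures. Their identification away from the two ends uses the idea of Aaronson, Nakada, Sarig and Solomyak \cite{ANSS}, that an ergodic Radon measure of a skew product should be shown to be proportional to its translates.

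\begin{lem}\label{positive}
Let $x,x':\Omega\to\PP$ be non-zero and locally constant, with $w(x)\preceq w(x')$, and let $\epsilon>0$. Then for all large $n$,
$$
N_{x_n(\eta)}(t+\epsilon)\geq N_{x_n'(\eta)}(t)\quad\mbox{for all }\eta\in\Omega,\ t\in\R.
$$
\end{lem}
\begin{pf}
Put $y=z^{-\epsilon}x-x'$ and $\phi^-=N_{Q_y^-}$. By Lemma \ref{spos}, $\phi^-$ is non-zero and $S_-$-positive. Its support contains an interval, so $\supp\phi^-+S_-$ contains a half-line $(E-1,\infty)$. The corresponding facts hold at the upper end.

\medskip
\noindent{\it The skew product.} Let $\Gamma_0$ be the countable group generated by the values of the terms of $H$ and the levels of $y$. Let $\tilde\R$ be $\R$ with a new immediate predecessor added for each point of $\Gamma_0$, in the order topology. This space is locally compact and second countable, and has a basis of compact open intervals. Our step functions extend continuously to it by their left limits, and they remain $S_\pm$-positive. On $\Omega\times\tilde\R$ put
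$$
(\sigma,t)\approx_n(\sigma',t')\quad\mbox{if}\quad\sigma\sim_n\sigma'\mbox{ and }t+H_n(\sigma)=t'+H_n(\sigma').
$$
Orbits, invariance and ergodicity will refer to the union of these finite equivalence relations.

Since $m_x=m_{x'}$, we have $|y_n(\eta)|=0$ for large $n$. Fix such an $n_0$, large enough also for (\ref{factor}) to hold up to level $E$, and similarly at the upper end. Replace $y$ by the function with the same $y_{n_0}$ which is supported on $C(\sigma^-,n_0)$. Then
$$
\phi(\sigma,t)=N_{y(\sigma)}(t)
$$
is continuous, with compact open support. For $n\geq n_0$ its sum over the $\approx_n$-class of $(\sigma,t)$ is $N_{y_n(\sigma)}(t+H_n(\sigma))$. We must show that these sums are all non-negative for large $n$.

If $\sigma\in\Omega_-$, the orbit of $(\sigma,t)$ is determined by its {\em height} $u=t+e_-(\sigma)$. By (\ref{factor}), for large $n$ the class sum is
\begin{equation}\label{sum}
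\sum_{\sigma'\sim_n\sigma}\phi^-(u-e_-(\sigma')),
\end{equation}
and $n=n_0$ is large enough if $u\leq E$. A non-zero value of $\phi$ is itself a class sum at stage $n_0$. Hence an orbit of height $u$ can meet $\supp\phi$ only if $u\in\supp\phi^-+S_-$.

Let $U$ be the union of the orbits which meet $\supp\phi$; it is open. Suppose that for infinitely many $n$ there is a $\approx_n$-class with negative sum. Let $\mu_n$ be counting measure on this class, normalized by $\mu_n(|\phi|)=1$. A compact subset of $U$ is covered by finitely many images of pieces of $\supp\phi$ under local changes. So its $\mu_n$-measure stays bounded, and $(\mu_n)$ has a vague limit point on $U$. For the same reason the invariant Radon measures $\mu$ on $U$ with $\mu(|\phi|)=1$ form a compact convex set. The limit point belongs to this set and satisfies $\mu(\phi)\leq0$. Hence some extreme point $\mu$, which is ergodic, satisfies $\mu(\phi)\leq0$.

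This measure is carried by the part over $\Omega_-$, over $\Omega_+$, or over the complement $\Omega_0$ of these two sets. We show that $\mu(\phi)>0$ in each case, which is a contradiction.

\medskip
\noindent{\it Measures over $\Omega_\pm$.} In the first case $\mu$ is a multiple of counting measure on an orbit of some height $u$. Write $u=u_0+s$, where $u_0$ is a minimal point of $\phi^-$ and $s\in S_-$. By (\ref{sum}), the classes of $(\sigma^-,u_0)$ have sum $\phi^-(u_0)>0$ for large $n$. So $\supp\phi$ contains a point $(\sigma,t)$ of height $u_0$.

If $s\neq0$, insert in $\sigma$ a distant translate of a pattern of energy $s$, keeping $t$ fixed. This produces infinitely many points of height $u$ in $\supp\phi$, contrary to $\mu(|\phi|)=1$. So $s=0$, and $\mu(\phi)$ is a positive multiple of $\phi^-(u_0)$. The second case follows by reflecting $\tilde\R$ and replacing $H$ by $-H$.

\medskip
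\noindent{\it Measures over $\Omega_0$.} We first show that the orbit of $(\sigma,t)$ is dense if $\sigma\in\Omega_0$. Let a cylinder and an open interval $I$ be given, and let $c_2$ bound the energy difference of a change of one letter. By (\ref{dense}) there are finitely many patterns in $\Omega_-$, with energies $s_i$, such that $\bigcup_i(I+s_i)$ contains an interval of length $2c_2$.

Change $\sigma$ so that it lies in the cylinder and equals $\sigma^-$ on a separate box, large enough to hold any of these patterns with a margin $r$. Then change other letters, one at a time. This moves $t$ in steps of at most $c_2$. By Lemma \ref{gibbs}(1), applied at both ends, it can move $t$ arbitrarily far in either direction. So we can reach some $I+s_i$, and inserting the $i$-th pattern brings $t$ into $I$. The orbit is therefore dense, and $\Omega_0\times\tilde\R\subset U$.

Regard $\mu$ as a $\sigma$-finite measure on $\Omega\times\tilde\R$ carried by $\Omega_0\times\tilde\R$. For $a\in\Gamma$ put $\mu_a(Y)=\mu(Y+a)$, translating the second coordinate. We claim that $\mu_a$ is proportional to $\mu$.

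Take infinitely many disjoint translates $B_1,B_2,\dots$ of a box. By ergodicity there is a pattern $\pi$ which occurs in infinitely many $B_j$, for almost every point. Let $\pi'$ be any pattern which agrees with $\pi$ within distance $r$ of the complement of the box, and let $a$ be their energy difference. Interchange $\pi$ and $\pi'$ in the first $B_j$, $j\geq J$, in which one of them occurs. This is an involution within orbits, so it preserves $\mu$. If $Y$ is the product of a cylinder and an interval, taking $J$ large gives
$$
\mu(Y)\leq\mu(Y+a)+\mu(Y-a).
$$
The three measures are finite near each point of $\Omega_0\times\tilde\R$. So the inequality extends to all Borel sets.

Ergodic invariant $\sigma$-finite measures are proportional or mutually singular. Hence $\mu_a$ or $\mu_{-a}$ is proportional to $\mu$, and then both are. The set of such $a$ is a group. Given $s\in S_-$, take the box large and make two choices of $\pi'$: one equal to $\sigma^-$ in the interior, and the other with a pattern of energy $s$ inserted at the centre. The two values of $a$ differ by $s$. Since $S_-$ generates $\Gamma$, the claim follows.

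Write $\mu_a=\kappa(a)\mu$, where $\kappa:\Gamma\to(0,\infty)$ is a homomorphism. The cylinders $C$ for which $C\times[-2,2]\subset U$ cover $\Omega_0$, and one of them has $\mu(C\times[-1,1])>0$. So $\kappa$ is bounded on $\Gamma\cap[-1,1]$. As $\Gamma$ is dense, $\kappa(a)=e^{-\beta a}$ for some $\beta\in\R$. Project $\mu$ to $\Omega\times\R$. Over any Borel subset of such a cylinder, $e^{\beta t}d\mu$ gives a Radon measure on $\R$ invariant under $\Gamma$, hence a multiple of Lebesgue measure. Thus
$$
d\mu=d\nu(\sigma)\,e^{-\beta t}dt
$$
for a non-zero measure $\nu$ on $\Omega$.

The invariance of $\mu$ says that $\nu$ satisfies the Gibbs relations at $\beta$. It is finite on a cylinder, and finitely many local changes of this cylinder cover $\Omega$, so it is finite. Rescale so that $\nu(\Omega)=1$. For $\beta\neq0$ we obtain
$$
\mu(\phi)=\frac{Z_y(\beta,\nu)}{\beta}=m_x\,\frac{e^{-\beta(F_x-\epsilon)}-e^{-\beta F_{x'}}}{\beta}>0,
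$$
because $F_x\leq F_{x'}$. For $\beta=0$, continuity on $K$ gives $\mu(\phi)=m_x(F_{x'}-F_x+\epsilon)>0$.
\end{pf}

The hypothesis of a single ground state was used to describe the lower end of the invariant by one series. This suggests:

\medskip
\noindent{\it Problem.} Find the data which replace $S_\pm$ in Theorem \ref{B} when there are several ground states, as for the Ising model in zero field.

\medskip
\small
\begin{thebibliography}{99}

\bibitem{ANSS} J. Aaronson, H. Nakada, O. Sarig and R. Solomyak, Invariant measures and asymptotics for some skew products, Israel J. Math. 128 (2002).

\bibitem{vdB} J. van den Berg, A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet, Comm. Math. Phys. 152 (1993).

\bibitem{BK} O. Bratteli and A. Kishimoto, AF flows and continuous symmetries, arXiv:math/0008179.

\bibitem{BR} O. Bratteli and D.W. Robinson, {\em Operator algebras and quantum statistical mechanics}, I, II, Springer.

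\bibitem{CP} R.W. Carey and J.D. Pincus, Unitary equivalence modulo the trace class for self-adjoint operators, Amer. J. Math. 98 (1976).

\bibitem{Ell} G.A. Elliott, On the classification of inductive limits of sequences of semisimple finite-dimensional algebras, J. Algebra 38 (1976).

\bibitem{Geo} H.-O. Georgii, {\em Gibbs measures and phase transitions}, de Gruyter, 1988.

\bibitem{GH} K.R. Goodearl and D. Handelman, Rank functions and $K_0$ of regular rings, J. Pure Appl. Algebra 7 (1976).

\bibitem{GR} R.B. Griffiths and D. Ruelle, Strict convexity (``continuity'') of the pressure in lattice systems, Comm. Math. Phys. 23 (1971).

\bibitem{Han} D. Handelman, Positive polynomials and product type actions of compact groups, Mem. Amer. Math. Soc. 320 (1985).

\bibitem{HR} D. Handelman and W. Rossmann, Actions of compact groups on AF $C^*$-algebras, Illinois J. Math. 29 (1985).

\bibitem{HM} C. Houdayer and A. Marrakchi, The classification of flows on II$_1$ factors and Connes' bicentralizer problem, arXiv:2609.11462.

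\bibitem{K0} A. Kishimoto, Locally representable one-parameter automorphism groups of AF algebras and KMS states, Rep. Math. Phys. 45 (2000).

\bibitem{K1} A. Kishimoto, Examples of one-parameter automorphism groups of UHF algebras, arXiv:math/0008003.

\bibitem{K2} A. Kishimoto, UHF flows and the flip automorphism, arXiv:math/0011140.

\bibitem{K3} A. Kishimoto, Approximate AF flows, arXiv:math/0501263.

\bibitem{MS} H. Matui and Y. Sato, Decomposition rank of UHF-absorbing $C^*$-algebras, arXiv:1303.4371.

\bibitem{Sak} S. Sakai, {\em Operator algebras in dynamical systems}, Cambridge Univ. Press, 1991.

\bibitem{Sz} G. Szab\'o, The classification of Rokhlin flows on $C^*$-algebras, arXiv:1706.09276.

\bibitem{Tun} S. Tuncel, A dimension, dimension modules, and Markov chains, Proc. London Math. Soc. 46 (1983).

\end{thebibliography}

\end{document}
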